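\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{assum}{Assumptions}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Ei}{\mathbf E^\imath}
\newcommand{\Li}{\mathbb E^\imath}
\newcommand{\HH}{\mathbf H}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\e}{\mathbf e}
\newcommand{\sT}{\mathsf T}
\newcommand{\sD}{\mathsf D}
\newcommand{\sR}{\mathsf R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\br}[1]{\langle #1\rangle}
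\newcommand{\hA}{\hat A}
\newcommand{\hH}{\hat H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}

\title[The stable spherical DAHA of type $C^\vee C$]
{The stable spherical DAHA of type $C^\vee C$: a finite presentation and modular symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schiffmann and Vasserot identified the large rank limit of the spherical double affine Hecke algebras of $GL_n$ with the elliptic Hall algebra. We solve the corresponding problem for the six-parameter algebras of type $C^\vee C_n$, which govern Koornwinder polynomials. The limit is a toroidal analogue of the $q$-Onsager algebra. We give a loop presentation for it, a Levendorskii presentation with four generators, and a PBW theorem. The relations do not involve the four Askey--Wilson parameters and are symmetric in $q^{-1}$, $t$ and $q/t$. We also construct an action of $PGL_2(\Z)$ on the limit.
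\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

The spherical double affine Hecke algebra (DAHA) of $GL_n$ contains both the symmetric Laurent polynomials and the Macdonald operators. Schiffmann and Vasserot \cite{SV1,SV2} proved that, as $n\to\infty$, these algebras converge to the elliptic Hall algebra of Burban and Schiffmann \cite{BS}. The latter has a loop presentation \cite{Sc}, which identifies it with quantum toroidal $\mathfrak{gl}_1$ \cite{Mi}. Thus one algebra, with explicit relations and an action of $SL_2(\Z)$, controls Macdonald theory of type $\mathsf A$ in all ranks.

For the other classical root systems, the central objects are the Koornwinder polynomials \cite{Ko1}. They depend on $q$, $t$ and four Askey--Wilson parameters, and they are governed by the DAHA of type $C^\vee C_n$ of Noumi and Sahi \cite{No,Sa}. Let $\SH_n$ be its spherical subalgebra. The problem considered here is to describe the large rank limit of $\SH_n$ by generators and relations.

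To our knowledge this problem has remained open, although several neighbouring results are available. For $n=1$, the algebra $\SH_1$ is a central quotient of the Askey--Wilson algebra \cite{Ko2}, and it receives a map from the $q$-Onsager algebra \cite{Te}. Rains \cite{Ra} lifted the Koornwinder polynomials to infinitely many variables. Di Francesco and Kedem \cite{DFK} studied Gaussian translates of the Koornwinder operators. Stable limits of rational Cherednik algebras, including type $\mathsf B$, were studied by Etingof, Kalinov and Rains \cite{EKR}. Morton, Pokorny and Samuelson \cite{MPS} presented the Kauffman skein algebra of the torus. It has the size expected of the limit, but its relations contain a single deformation parameter.

The closest earlier work on the algebraic side is by Feigin, Jimbo, Mukhin and Vilkoviskiy \cite{FJMV}; see also \cite{FJM}. In order to deform $W$-algebras of types $\mathsf{BCD}$, they introduced a comodule algebra over quantum toroidal $\mathfrak{gl}_1$. Its relations resemble the loop presentation of the $q$-Onsager algebra \cite{LW}. Our relations \eqref{R1}--\eqref{R3} have the same shape as theirs, and we do not claim this shape as new.

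\subsection{Main results}

Let $q_1q_2q_3=1$ and $\F=\C(q_1,q_2)$. In \S\ref{s:def} we define an $\F$-algebra $\Ei$, with real generators $A_r$ $(r\in\Z)$ and commuting imaginary generators $H_m$ $(m\ge1)$. Its relations are at most cubic in the real generators, and they are symmetric in $q_1,q_2,q_3$.

\begin{maintheorem}\label{main1}
The algebra $\Ei$ has a presentation with the four generators $A_0,A_1,H_1,H_2$ and nineteen relations.
\end{maintheorem}

The relations are listed in \S\ref{ss:lev}, and the precise statement is Theorem \ref{thm:lev}.

Now let $\K$ be the field of rational functions in the six parameters of $\SH_n$, and put $(q_1,q_2,q_3)=(q^{-1},t,q/t)$. The next result solves the problem stated above.

\begin{maintheorem}\label{main2}
For every $n\ge1$ there is an explicit surjective homomorphism
\[
\pi_n\colon \K\otimes_\F\Ei\to\SH_n .
\]
Up to scalar factors and additive constants, it sends $H_m$ to the $m$-th power sum and $A_0$ to the Koornwinder operator. Every non-zero element of $\K\otimes_\F\Ei$ has non-zero image for all sufficiently large $n$.
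\end{maintheorem}

This combines Theorems \ref{thm:hom}, \ref{thm:inj} and \ref{thm:surj}. It says that the relations of $\Ei$ generate all the relations which hold in $\SH_n$ for large $n$. In particular, the limit is independent of the Askey--Wilson parameters, which enter only through the maps $\pi_n$. A PBW theorem is obtained along the way (Corollary \ref{cor:pbw}).

\begin{maintheorem}\label{main3}
The group $PGL_2(\Z)$ acts on $\Ei$, with $PSL_2(\Z)$ acting by automorphisms and its complement by anti-automorphisms. The action lifts the Gaussian and duality symmetries of all the algebras $\SH_n$.
\end{maintheorem}

Formulae for the action are given in Theorem \ref{thm:mod}.

\subsection{Techniques}

Our method comes from the work of Li and Prze\'zdziecki \cite{LP} on shifted quantum affine symmetric pairs, which builds on \cite{Le,FT}. They recover a loop presentation from finitely many of its relations, by commuting with imaginary modes inside a simultaneous induction. The real--imaginary relations are deduced from an identity in a free algebra. We follow this plan in \S\ref{s:proof}. Our injectivity and centralizer arguments are likewise modelled on \cite[\S7.3]{LP}.

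Three further problems arise here. First, the structure function is cubic, so there are cubic relations although there is only one real current. In type $\mathsf A$, all of them are generated from one by multiplication by power sums. Here the imaginary modes only supply differences of opposite power sums. We show that these suffice, by locating the support of the cubic relations (\S\ref{ss:cubic}).

Secondly, the cubic relation has to be verified in $\SH_n$. We avoid a third order computation by showing that Sahi's duality turns it into a consequence of the quadratic relation.

Thirdly, the duality acts non-trivially on $\K$, and it could move $H_2$ by a scalar which does not lie in $\F$. We exclude this using the injectivity theorem.

\subsection{Perspectives}

We determine the stable relations, but not the kernel of $\pi_n$ for fixed $n$. Surjectivity is proved for generic parameters only; see Remark \ref{rem:spec} for what survives specialization. We do not claim that the nineteen relations are independent.

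The operators of \S\ref{s:real} resemble the $\imath$GKLO operators discussed in \cite[\S1.1]{LP}. This suggests a comparison with $K$-theoretic Coulomb branches, in the spirit of \cite{SSWX}. We also expect a suitable form of $\Ei$ to specialize to the skein algebra of \cite{MPS}, whose relations appear in \eqref{eq:torus}. Neither comparison is carried out here.

\section{The toroidal $q$-Onsager algebra}\label{s:def}

Throughout, we set
\[
g(z,w)=\prod_{i=1}^3(z-q_iw),\qquad
\kappa_m=\prod_{i=1}^3(1-q_i^m)=\sum_{i=1}^3(q_i^{-m}-q_i^m),
\]
and we abbreviate $g_{ab}=g(z_a,z_b)$ and $g=g_{12}$. Let $P_k=\F[z_1^{\pm1},\dots,z_k^{\pm1}]$, and let $\Lambda_k\subset P_k$ be the subring of symmetric elements. It contains the elementary symmetric polynomials $e_j$ and the elements
\[
d_m=\sum_{a=1}^k(z_a^m-z_a^{-m}).
\]
Given elements $A_r$ of an algebra, define $A[f]$, for $f\in P_k$, by linearity and
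\[
A[z_1^{r_1}\cdots z_k^{r_k}]=A_{r_1}\cdots A_{r_k}.
\]
We write $[z^3]$ for the operation of taking the coefficient of $z^3$ in a Laurent series in $z$.

\subsection{Series definition}

Put
\[
\Theta(z)=\sum_{j\ge0}\Theta_jz^j=\exp\Big(\sum_{m\ge1}\frac{\kappa_m}{m}H_mz^m\Big).
\]
We also set
\[
\nu=\frac{\kappa_2}{2\kappa_1},\qquad
\theta=\kappa_1^{-1}\Theta_2=\nu H_2+\frac{\kappa_1}{2}H_1^2 .
\]

\begin{defi}
The $\F$-algebra $\Ei$ has generators $A_r$ $(r\in\Z)$ and $H_m$ $(m\ge1)$, and relations
\begin{align}
[H_l,H_m]&=0,\label{R1}\\
[A_r,H_m]&=A_{r+m}-A_{r-m},\label{R2}\\
\kappa_1A[gh]&=[z^3]\,\frac{h(z,z^{-1})\,\Theta(z)}{1-z^2}\qquad(h\in\Lambda_2),\label{R3}\\
\big[[A_{r+1},A_{r-1}]-\theta,\,A_r\big]&=0.\label{R4}
\end{align}
\end{defi}

Relation \eqref{R2}, for a given $m$ and all $r$, implies
\begin{equation}\label{eq:rule}
\big[A[f],H_m\big]=A[d_mf]\qquad(f\in P_k).
\end{equation}

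\subsection{Relations term-by-term}

We record two families of instances of \eqref{R3}. Since $2\nu=2+\sum_i(q_i+q_i^{-1})$, the choice $h=e_2^r$ gives
\begin{multline}\label{eq:low}
[A_{r+3},A_r]-(\nu-1)[A_{r+2},A_{r+1}]\\
+\frac{\kappa_1}{2}(A_{r+1}A_{r+2}+A_{r+2}A_{r+1})=\kappa_1^{-1}(\Theta_3+\Theta_1).
\end{multline}
The choice $h=e_1^{l-3}$, with $l\ge3$, gives
\begin{equation}\label{eq:Hl}
\kappa_1A[ge_1^{l-3}]=\frac{\kappa_l}{l}H_l+(\text{a polynomial in }H_1,\dots,H_{l-1}).
\end{equation}
By \eqref{R2} and \eqref{eq:Hl}, the algebra $\Ei$ is generated by $A_0,A_1,H_1,H_2$.

\subsection{Levendorskii presentation}\label{ss:lev}

In the free algebra on $A_0,A_1,H_1,H_2$, define the remaining $A_r$ by
\[
A_{r+1}-A_{r-1}=[A_r,H_1].
\]
Define $H_l$, for $l\ge3$, recursively by \eqref{eq:Hl}. Here the monomials in each $\Theta_j$ are written with increasing indices. Let $\Li$ be the quotient by the relations
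\begin{align}
[H_1,H_m]&=0&&(2\le m\le5),\label{L1}\\
[A_r,H_m]&=A_{r+m}-A_{r-m}&&(2\le m\le5,\ r=0,1),\label{L2}\\
A[g\,(e_2-1)e_2^r]&=0&&(r=0,1,2),\label{L3}\\
\big[[A_{r+1},A_{r-1}]-\theta,A_r\big]&=0&&(r=0,1,2,3).\label{L4}
\end{align}

\begin{thm}\label{thm:lev}
The natural map $\Li\to\Ei$ is an isomorphism.
\end{thm}

\begin{proof}
The relations \eqref{L1}--\eqref{L4} hold in $\Ei$, so the map is a surjective homomorphism. In \S\ref{s:proof} we derive \eqref{R1}--\eqref{R3} in $\Li$ and bound the size of $\Li$ from above. In \S\ref{ss:inj} this bound is used to show that no non-zero element of $\Li$ is killed by all the composites $\Li\to\Ei\to\SH_n$.
\end{proof}

\section{Proof of the Levendorskii presentation}\label{s:proof}

In this section, $A_r$ and $H_m$ denote elements of $\Li$.

\subsection{Preliminaries}

The \emph{degree} of an element of $\Lambda_2=\F[e_1,e_2^{\pm1}]$ will mean its degree in $e_1$. It equals the maximum of $|r-r'|$ over the monomials $z_1^rz_2^{r'}$ which occur in it. Set
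\[
R(h)=\kappa_1A[gh],\qquad \mathcal N_N=(e_2-1)\cdot\{h\in\Lambda_2:\deg h\le N\}.
\]
The right side of \eqref{R3} vanishes on $\mathcal N_N$, and \eqref{R3} holds for powers of $e_1$ by definition. Hence \eqref{R3} holds in degrees at most $N$ if and only if $R(\mathcal N_N)=0$.

\begin{lem}\label{lem:base}
Relation \eqref{R2} holds for $m\le5$ and all $r$. Moreover, $R(\mathcal N_0)=0$.
\end{lem}

\begin{proof}
For $m=1$, relation \eqref{R2} is the definition of $A_r$. For $2\le m\le5$, let $E_r$ be the difference of its two sides. By \eqref{L1}, we have $[E_r,H_1]=E_{r+1}-E_{r-1}$. Since $E_0=E_1=0$, all the $E_r$ vanish.

By \eqref{eq:rule}, the kernel of $R$ is now an $\F[d_1,d_2]$-submodule of $\Lambda_2$. In two variables,
\begin{equation}\label{eq:dm}
d_m=(z_1^m+z_2^m)(1-e_2^{-m}),
\end{equation}
and therefore
\[
2(e_2-1)(e_2-e_2^{-1})+(e_2-1)d_2-(e_2+1)d_1^2=0.
\]
This is a linear relation over $\F[d_1,d_2]$ between four consecutive powers of $e_2$, with invertible extreme coefficients. So every power of $e_2$ lies in the $\F[d_1,d_2]$-span of $1,e_2,e_2^2$. The claim follows from \eqref{L3}.
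\end{proof}

\subsection{Simultaneous induction}

For $N\ge0$, consider the statements:
\begin{itemize}
\item[$(\mathtt A_N)$] $[H_l,H_m]=0$ whenever $l+m\le N+3$;
\item[$(\mathtt B_N)$] $R(\mathcal N_N)=0$;
\item[$(\mathtt C_N)$] relation \eqref{R2} holds for $m\le N+3$ and all $r$.
\end{itemize}
For $N=0$ they follow from \eqref{L1} and Lemma \ref{lem:base}.

\subsubsection{Proof of $(\mathtt A_{N+1})$ and $(\mathtt B_{N+1})$}

\begin{assum}
$(\mathtt A_N)$, $(\mathtt B_N)$ and $(\mathtt C_N)$.
\end{assum}

The map $R$ vanishes on $\mathcal N_N+d_1\mathcal N_N$. By \eqref{eq:dm}, this subspace contains every element $(e_2-1)^2e_1^{N+1}e_2^r$. So $(\mathtt B_{N+1})$ reduces to the vanishing of
\[
\rho=R\big((e_2-1)e_1^{N+1}\big).
\]
Let $l+m=N+4$, with $l\ge3$ and $m\ge1$. We have $1-e_2^{-m}\equiv m(e_2-1)$ modulo $(e_2-1)^2$. Hence \eqref{eq:dm} gives $R(d_me_1^{l-3})=m\rho$. Commuting \eqref{eq:Hl} with $H_m$, and using $(\mathtt A_N)$, we obtain
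\begin{equation}\label{eq:rho}
[H_l,H_m]=lm\,\kappa_l^{-1}\rho .
\end{equation}
If $N\le1$, take $m=1$. Then \eqref{L1} gives $\rho=0$. If $N\ge2$, add the instances $(l,m)=(3,N+1)$ and $(N+1,3)$. This gives $(\kappa_3^{-1}+\kappa_{N+1}^{-1})\rho=0$, so again $\rho=0$. This proves $(\mathtt B_{N+1})$, and \eqref{eq:rho} proves $(\mathtt A_{N+1})$.

\subsubsection{Proof of $(\mathtt C_{N+1})$}

\begin{assum}
$(\mathtt A_{N+1})$, $(\mathtt B_{N+1})$ and $(\mathtt C_N)$.
\end{assum}

Put $m=N+4$. By Lemma \ref{lem:base}, we may assume that $N\ge2$. Let $h=(e_1-e_3)^{N-2}e_3^r\in\Lambda_3$, so that
\[
h(z,z^{-1},w)=(z+z^{-1})^{N-2}w^r.
\]
We evaluate $\kappa_1A[g_{12}g_{13}g_{23}h]$ in two ways. The polynomial $g_{13}g_{23}h$ is symmetric in $z_1,z_2$, and has degree at most $N+1$ in that pair. The same is true of $g_{12}g_{13}h$ and the pair $z_2,z_3$. So we may apply \eqref{R3} to either pair, and we get
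\begin{multline}\label{eq:key}
[z^3]\,\frac{(z+z^{-1})^{N-2}}{1-z^2}\Big(\Theta(z)\,A\big[g(z,w)g(z^{-1},w)w^r\big]\\
-A\big[g(w,z)g(w,z^{-1})w^r\big]\,\Theta(z)\Big)=0.
\end{multline}
Here $A[\,\cdot\,]$ is applied to the variable $w$.

Both products of structure functions have lowest term $-w^3z^{-3}$. Hence \eqref{eq:key} is the sum of $[A_{r+3},\Theta_m]$ and terms involving $\Theta_j$ with $j<m$. Use $(\mathtt C_N)$ to move the real generators to the right of $H_1,\dots,H_{m-1}$. By $(\mathtt A_{N+1})$, the imaginary factors in each resulting monomial commute. Thus \eqref{eq:key} becomes
\begin{equation}\label{eq:univ}
[A_{r+3},H_m]=\sum_iQ_i(H_1,\dots,H_{m-1})A_i
\end{equation}
for some universal polynomials $Q_i$.

To identify them, consider the algebra defined by \eqref{R1} and \eqref{R2} alone. It is the semidirect product of a polynomial algebra and a free algebra. In it we have
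\[
A[f]\,\Theta(z)=\Theta(z)\,A\Big[f\exp\sum_{j\ge1}\frac{\kappa_j}{j}z^j(w^j-w^{-j})\Big].
\]
Since $\exp\sum_j\kappa_jv^j/j=\prod_i(1-q_iv)/(1-q_i^{-1}v)$, the exponential equals
\[
\frac{g(z,w)g(z^{-1},w)}{g(w,z)g(w,z^{-1})}.
\]
So \eqref{eq:key}, and hence \eqref{eq:univ}, holds in the semidirect product. There the $A_i$ are linearly independent over the polynomial algebra. Therefore the right side of \eqref{eq:univ} is identically $A_{r+3+m}-A_{r+3-m}$.

This completes the induction. Relations \eqref{R1}--\eqref{R3} hold in $\Li$.

\subsection{The cubic relations}\label{ss:cubic}

\subsubsection{The shuffle algebra}

We regard $\bigoplus_kP_k$ as the free algebra on the symbols $A_r$. Define $\Upsilon\colon P_k\to\Lambda_k$ and $\mathsf s\in P_3$ by
\[
\Upsilon(f)=\Sym\Big(f\prod_{a<b}\frac{g_{ba}}{z_a-z_b}\Big),\qquad
\mathsf s=\frac{z_1}{z_2}-\frac{z_2}{z_1}-\frac{z_2}{z_3}+\frac{z_3}{z_2},
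\]
where $\Sym$ is the sum over all permutations. Note that $A[e_3^r\mathsf s]=[[A_{r+1},A_{r-1}],A_r]$. We use the following results from type $\mathsf A$.

\begin{thm}\label{thm:shuffle}
\leavevmode
\begin{enumerate}
\item \textup{\cite{Sc,SV2}} The kernel of $\Upsilon$ is the two-sided ideal generated by $g\Lambda_2$ and $\mathsf s\Lambda_3$.
\item \textup{\cite{Ne}} The ideal $J=\Upsilon(P_3)$ consists of all elements of $\Lambda_3$ which vanish on the two wheels $(z,q_1z,q_1q_2z)$ and $(z,q_2z,q_1q_2z)$.
\end{enumerate}
\end{thm}

In \cite{Sc} only the cubic elements $e_3^r\mathsf s$ are imposed. Their other $\Lambda_3$-multiples arise there as commutators with Cartan generators. See also \cite{NSS}.

\subsubsection{Key lemma}

Let $\mathcal Q\subset P_3$ be the degree three part of the ideal generated by $g\Lambda_2$. It consists of the sums $g_{12}f_1+g_{23}f_2$, where $f_a$ is symmetric in $z_a,z_{a+1}$.

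\begin{lem}\label{lem:hex}
For $f,f'\in P_3$ we have $\Upsilon(f')f-\Upsilon(f)f'\in\mathcal Q$. In particular, $J\mathsf s\subset\mathcal Q$.
\end{lem}

\begin{proof}
Put $\bar g=g_{21}g_{31}g_{32}$ and $\Delta=\prod_{a<b}(z_a-z_b)$. List the permutations as
\[
w_0,\dots,w_5\ =\ 123,\ 213,\ 231,\ 321,\ 312,\ 132,
\]
with indices in $\Z/6$. Left multiplication by $(12)$, $(13)$, $(23)$ sends the index $j$ to $1-j$, $3-j$, $5-j$, respectively. Set
\[
f_j=(-1)^jw_j(\bar gf),\qquad f'_j=(-1)^jw_j(\bar gf'),\qquad \phi_{ij}=f_if'_j-f_jf'_i,
\]
and
\begin{align*}
\phi&=\phi_{01}+\phi_{02}+\phi_{51}+\tfrac12(\phi_{03}+\phi_{52}+\phi_{41}),\\
\phi'&=\phi_{05}+\phi_{04}+\phi_{15}+\tfrac12(\phi_{03}+\phi_{14}+\phi_{25}).
\end{align*}
Since $\Delta\Upsilon(f)=\sum_jf_j$, we have
\[
\phi+\phi'=\sum_j\phi_{0j}=\bar g\Delta\big(\Upsilon(f')f-\Upsilon(f)f'\big).
\]

The transposition $(12)$ sends $\phi$ to $-\phi$. On the hyperplane $z_1=z_3$ we have $f_{3-j}=-f_j$, and on $z_2=z_3$ we have $f_{5-j}=-f_j$. The same holds for $f'$. Either substitution makes $\phi$ vanish. So $\Delta$ divides $\phi$.

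The factors $g_{12}$, $g_{21}$, $g_{31}$, $g_{32}$ divide $f_j$ and $f'_j$ for $j$ in $\{1,2,3\}$, $\{4,5,0\}$, $\{5,0,1\}$, $\{0,1,2\}$, respectively. Each pair of indices occurring in $\phi$ meets all four sets. Hence $g_{12}\bar g\Delta$ divides $\phi$, and the quotient is symmetric in $z_1,z_2$. Thus $\phi/(\bar g\Delta)\in\mathcal Q$.

Negating all indices gives the same conclusion for $\phi'$, with $g_{23}$ in place of $g_{12}$. The last assertion follows because $\Upsilon(\mathsf s)=0$.
\end{proof}

\begin{lem}\label{lem:wheel}
The ring $\Lambda_3/J$ is spanned over $\F[d_1,d_2]$ by $1,e_3,e_3^2,e_3^3$.
\end{lem}

\begin{proof}
On each wheel, $e_1$ and $e_2/e_3$ restrict to non-zero multiples of $z$ and $z^{-1}$. The wheels are distinct orbits of the scaling action on $\operatorname{Spec}\Lambda_3$. Hence $\Lambda_3/J\cong\F[z^{\pm1}]\times\F[z^{\pm1}]$.

This ring is free of rank four over $\F[d_1]$, since $d_1=e_1-e_2/e_3$. The unit $e_3$ therefore satisfies a monic quartic equation over $\F[d_1]$ with invertible constant term. It remains to show that $d_1,d_2,e_3^{\pm1}$ generate $\Lambda_3/J$ as an algebra.

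The map to $\mathbb G_m$ given by $e_3$ is finite and unramified on the wheels. So it suffices to check that $d_1,d_2,e_3$ separate geometric points. Put
\[
\delta=d_1-e_3+e_3^{-1}=e_3^{-1}\prod_{a<b}(1-z_az_b).
\]
Newton's identities give
\[
d_2=(e_1+e_2/e_3)\,\delta+d_1(e_3+e_3^{-1}).
\]
If $\delta\ne0$, then $d_1,d_2,e_3$ determine $e_1$ and $e_2$, and hence the point. If $\delta=0$, then two coordinates have product $1$, and the third equals $e_3$. On a wheel, the first two are $q_i^{-1}e_3$ and $q_je_3$ for some $i\ne j$. Thus $e_3^2=q_i/q_j$. These six ratios are distinct, so $e_3$ determines the point.
\end{proof}

\subsubsection{The upper bound}

Filter $\Li$ and $\Ei$ by giving the $A_r$ degree one and the $H_m$ degree zero. By \eqref{R2}, the $k$-th filtered piece is
\[
F_k=\sum_{j\le k}\F[H_1,H_2,\dots]\,A[P_j].
\]

\begin{pro}\label{pro:bound}
If $f\in P_k$ and $\Upsilon(f)=0$, then $A[f]\in F_{k-1}\Li$.
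\end{pro}

\begin{proof}
The elements $f\in P_k$ with $A[f]\in F_{k-1}$, for varying $k$, span a two-sided ideal. It contains $g\Lambda_2$ by \eqref{R3}. Its degree three part is stable under $d_1$ and $d_2$, by \eqref{eq:rule}. It also contains $e_3^r\mathsf s$ for $0\le r\le3$, by \eqref{L4}. Lemmata \ref{lem:hex} and \ref{lem:wheel} now show that it contains $\mathsf s\Lambda_3$. Apply Theorem \ref{thm:shuffle}(1).
\end{proof}

\section{The DAHA of type $C^\vee C_n$}\label{s:daha}

\subsection{Definition}

Let $\K=\C(s,\tau,k,l,k_0,l_0)$, with $q=s^2$ and $t=\tau^2$. Embed $\F$ in $\K$ by $q_1=q^{-1}$, $q_2=t$. Write
\[
\br u=u-u^{-1},\qquad \zeta(u)=\tau^{-1}\frac{1-tu}{1-u}.
\]
Then $\kappa_m=\br{s^m}\br{\tau^m}\br{(s/\tau)^m}$. The Askey--Wilson parameters are $kl$, $-k/l$, $sk_0l_0$ and $-sk_0/l_0$.

Fix $n\ge1$ and let $\cY=\{x_1^{\pm1},\dots,x_n^{\pm1}\}$. For $y\in\cY$, let $\Gamma_y$ be the shift $y\mapsto qy$, so that $\Gamma_{y^{-1}}=\Gamma_y^{-1}$. Let $\cD_n$ be the algebra of difference operators generated by $\K(x_1,\dots,x_n)$ and these shifts.

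The group $W$ of signed permutations is generated by the adjacent transpositions $\sigma_1,\dots,\sigma_{n-1}$ and by $\sigma_n\colon x_n\mapsto x_n^{-1}$. Let $\sigma_0\colon x_1\mapsto q/x_1$, and put $\xi=s/x_1$. The DAHA $\HH_n$ is the subalgebra of $\cD_n\rtimes W$ generated by the $X_j^{\pm1}=x_j^{\pm1}$ and
\begin{gather*}
T_i=\tau+\zeta(x_i/x_{i+1})(\sigma_i-1)\qquad(0<i<n),\\
T_n=k+\frac{\br{kx_n}+\br l}{\br{x_n}}(\sigma_n-1),\qquad
T_0=k_0+\frac{\br{k_0\xi}+\br{l_0}}{\br\xi}(\sigma_0-1).
\end{gather*}
We need the following facts from \cite{No,Sa}; see also \cite{St1}.

\begin{itemize}
\item[(D1)] The $T_i$ generate an affine Hecke algebra of type $\widetilde C_n$, and $T_0-T_0^{-1}=\br{k_0}$. The elements
\[
Y_j=T_j\cdots T_{n-1}T_nT_{n-1}\cdots T_1T_0T_1^{-1}\cdots T_{j-1}^{-1}
\]
commute. The $W$-invariant Laurent polynomials in the $X_j$, or in the $Y_j$, commute with $T_1,\dots,T_n$. The symmetrizing idempotent $\e$ of the finite Hecke algebra projects onto the $W$-invariant functions.
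\end{itemize}

The spherical DAHA is $\SH_n=\e\HH_n\e$. Restriction to $W$-invariant functions identifies it with a subalgebra of $\cD_n$. It contains $p_m(X)=\sum_j(X_j^m+X_j^{-m})$ and $p_m(Y)=\sum_j(Y_j^m+Y_j^{-m})$.

\begin{itemize}
\item[(D2)] In $\SH_n$, the element $p_1(Y)$ is the Koornwinder operator
\[
p_1(Y)=\sum_{y\in\cY}V_y(\Gamma_y-1)+\frac{\br{kk_0\tau^{2n-1}}-\br{kk_0/\tau}}{\br\tau},
\]
where
\[
V_y=\frac{(\br{ky}+\br l)(\br{k_0sy}+\br{l_0})}{\br y\br{sy}}\prod_{y'\ne y^{\pm1}}\zeta(y/y').
\]
\item[(D3)] There is an anti-involution $\sD$ of $\HH_n$ which exchanges $X_j$ with $Y_j^{-1}$, and $k_0$ with $l$. It fixes $T_1,\dots,T_n$ and the other four parameters.
\end{itemize}

\subsection{The Gaussian}

Let $\sT$ be the automorphism of $\cD_n\rtimes W$ which exchanges $k_0$ with $l_0$, fixes $W$, the $x_j$ and the other parameters, and satisfies
\[
\sT(\Gamma_y)=\gamma(sy)\Gamma_y,\qquad \gamma(z)=z\,\frac{k_0z+l_0}{l_0z+k_0}.
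\]
It is well defined because $\gamma(z)\gamma(z^{-1})=1$. This is the algebraic form of conjugation by the Gaussian; compare \cite{St2}. One checks that
\begin{equation}\label{eq:gauss}
\gamma(z)\big(\br{l_0z}+\br{k_0}\big)=z\big(\br{k_0z}+\br{l_0}\big).
\end{equation}

\begin{lem}\label{lem:T}
We have $\sT(T_0)=\xi T_0+\br{l_0}$. Hence $\sT$ preserves $\HH_n$ and $\SH_n$. Moreover, $\sD$ fixes $\sT(p_1(Y))\in\SH_n$.
\end{lem}

\begin{proof}
We have $\sT(\sigma_0)=\gamma(\xi)\sigma_0$ and
\begin{equation}\label{eq:T0}
\br\xi\,T_0=\big(\br{k_0\xi}+\br{l_0}\big)\sigma_0-\br{k_0}\xi^{-1}-\br{l_0}.
\end{equation}
The first claim now follows from \eqref{eq:gauss}. The other generators of $\HH_n$ are fixed by $\sT$.

Write $Y_1=LT_0$. The word $L$ is a palindrome, so $\sD$ fixes $\xi T_0=sX_1^{-1}L^{-1}Y_1$. Hence $\sD$ fixes $\sT(T_0)$. Each $Y_j^{\pm1}$ contains a single factor $T_0^{\pm1}$. Therefore $\e p_1(Y)\e=\alpha\,\e T_0\e+\beta\e$ for some $\alpha,\beta\in\C(\tau,k,k_0)$. Since $\sD$ fixes $\sT(\alpha)$, $\sT(\beta)$ and $\e$, the last claim follows.
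\end{proof}

\section{Realization by difference operators}\label{s:real}

\subsection{Construction of the homomorphism}

Put $z_y=sy$ for $y\in\cY$. We add two indices $\epsilon=\pm1$, with $z_\epsilon=\epsilon$ and $\Gamma_\epsilon=1$. Define
\begin{gather*}
\Psi(z)=\big(\br{kz/s}+\br l\big)\big(\br{k_0z}+\br{l_0}\big)\prod_{y\in\cY}\zeta(z/z_y),\\
\Phi(z)=\frac{\Psi(z)}{\br z\br{\tau z/s}},\qquad
v_a=\frac1{\br s\br\tau}\Res_{z=z_a}\Phi(z)\frac{dz}z\quad(a\in\cY\sqcup\{\pm1\}).
\end{gather*}
Explicitly, $v_y=V_y/\br s$ and $v_\epsilon=-\Psi(\epsilon)/(2\kappa_1)$. Set
\[
\hA_r=\sum_az_a^rv_a\Gamma_a,\qquad
\hH_m=\frac{p_m(X)}{\br{s^m}}-\frac1{\kappa_m}\sum_\alpha(\alpha^m+\alpha^{-m}),
\]
where $\alpha$ runs over $kl/s$, $-k/(sl)$, $k_0l_0$ and $-k_0/l_0$. Writing the order zero part of the Koornwinder operator through products such as $v_{\pm1}$ goes back to van Diejen \cite{vD}. A hat on any other symbol means that it is formed from the $\hA_r$ and $\hH_m$.

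\begin{thm}\label{thm:hom}
The assignment $A_r\mapsto\hA_r$, $H_m\mapsto\hH_m$ defines a homomorphism $\pi_n\colon\K\otimes_\F\Ei\to\SH_n$.
\end{thm}

The proof occupies \S\ref{sss:basic}--\S\ref{sss:cub}.

\subsubsection{Basic relation check}\label{sss:basic}

Relation \eqref{R1} is clear. Relation \eqref{R2} follows from
\[
[\Gamma_a,p_m(X)]=\br{s^m}\br{z_a^m}\Gamma_a .
\]

\begin{lem}\label{lem:sym}
The operators $\hA_r$ and $\hH_m$ lie in $\SH_n$. They satisfy
\[
\sT\hA_r=\hA_{r+1},\quad \sT\hH_m=\hH_m,\quad \sD\hA_0=\hH_1,\quad \sD\hA_{\pm1}=\hA_{\pm1}.
\]
\end{lem}

\begin{proof}
The formula for $\sT\hA_r$ follows from \eqref{eq:gauss} and $\sT(\Psi(\epsilon))=\epsilon\Psi(\epsilon)$. The formula for $\sT\hH_m$ is immediate.

Apply the residue theorem to $\Phi(z)\,dz/z$. We have $\Phi(\infty)-\Phi(0)=\br{kk_0\tau^{2n-1}}$. Besides the $z_a$, the only finite non-zero poles are $\pm s/\tau$. There the product over $\cY$ equals $1$, so the sum of these two residues is
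\[
\frac{\br{k/\tau}\br{k_0s/\tau}+\br l\br{l_0}}{\br{s/\tau}}.
\]
Now use (D2) and the identity $\br{k/\tau}\br{k_0s/\tau}-\br{kk_0/\tau}\br{s/\tau}=\br{k/s}\br{k_0}$. This gives the first of the formulae
\begin{align*}
\hA_0&=\frac{p_1(Y)}{\br s}-\frac{\br{k/s}\br{k_0}+\br l\br{l_0}}{\kappa_1},\\
\hH_1&=\frac{p_1(X)}{\br s}-\frac{\br{k/s}\br l+\br{k_0}\br{l_0}}{\kappa_1}.
\end{align*}
The second is the definition of $\hH_1$. So $\hA_0\in\SH_n$ and $\sD\hA_0=\hH_1$.

By Lemma \ref{lem:T}, all the $\hA_r$ lie in $\SH_n$, and $\sD$ fixes $\hA_1=\sT\hA_0$. Finally, $\sD$ fixes $[\hA_0,\hH_1]=\hA_1-\hA_{-1}$.
\end{proof}

\subsubsection{The quadratic relation}

We have
\begin{align*}
(\br{uz}+\br{u'})(\br{u/z}+\br{u'})&=-z^{-2}\prod_{\alpha\in\{uu',\,-u/u'\}}(1-\alpha z)(1-z/\alpha),\\
\prod_y\zeta(z/z_y)\zeta(z^{-1}/z_y)&=\prod_y\frac{(1-tzy/s)(1-szy/t)}{(1-zy/s)(1-szy)}.
\end{align*}
Taking logarithms, we find that the expansion at $z=0$ satisfies
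\begin{equation}\label{eq:Theta}
\Psi(z)\Psi(z^{-1})=z^{-4}\hat\Theta(z).
\end{equation}

Next, set
\[
\omega(u)=\frac{\zeta(u/q)}{\zeta(u)}=\frac{(1-u)(1-u/q_3)}{(1-q_1u)(1-q_2u)},\qquad
\Omega(z,w)=\frac{\omega(w/z)}{\omega(wz)}.
\]
For every index $a$, including $a=\pm1$, we have
\begin{equation}\label{eq:shift}
\Gamma_a(\Phi(w))=\Omega(z_a,w)\Phi(w).
\end{equation}
Moreover,
\begin{equation}\label{eq:anti}
g(z,w)\,\omega(w/z)=(z-w)(z-q_3w)(z-q_3^{-1}w).
\end{equation}
In particular, $g(z,w)\Omega(z,w)$ is antisymmetric.

Let $h\in\Lambda_2$. Then
\[
\hA[gh]=\sum_{a,b}(gh)\big(z_a,\Gamma_a(z_b)\big)\,v_a\,\Gamma_a(v_b)\,\Gamma_a\Gamma_b .
\]
We compare the terms with the residues of the form
\[
\eta=\Psi(z)\Psi(z^{-1})\,h(z,z^{-1})\,\frac{dz}{z^2-1}.
\]
There are four cases.

(i) Suppose that $a\ne b$, and that $a,b$ are not mutually inverse elements of $\cY$. Then $\Gamma_a(z_b)=z_b$ and $\Gamma_a(v_b)=\Omega(z_a,z_b)v_b$. The terms $(a,b)$ and $(b,a)$ cancel.

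(ii) Suppose that $a=b\in\cY$. The term vanishes because $g(z,qz)=0$.

(iii) Suppose that $a=y$ and $b=y^{-1}$. Then $\Gamma_a(z_b)=z_y^{-1}$ and $\Gamma_a\Gamma_b=1$. The residue of $1/\omega(u)$ at $u=1$ is $\kappa_1/\br{s/\tau}^2$. So \eqref{eq:shift} gives
\[
\Gamma_a(v_b)=\frac{\kappa_1\,\omega(z_y^{-2})\,\Phi(z_y^{-1})}{\br s\br\tau\br{s/\tau}^2}.
\]
By \eqref{eq:anti}, we have $g(z,z^{-1})\omega(z^{-2})=\br z\br{\tau z/s}\br{sz/\tau}$. Hence the term equals $\kappa_1^{-1}\Res_{z_y}\eta$.

(iv) Suppose that $a=b=\epsilon$. Since $g(\epsilon,\epsilon)=\epsilon\kappa_1$, the term equals
\[
\frac{\epsilon\,h(\epsilon,\epsilon)\Psi(\epsilon)^2}{4\kappa_1}=\frac1{2\kappa_1}\Res_\epsilon\eta .
\]

The form $\eta$ is invariant under $z\mapsto z^{-1}$. Its poles lie among $z_y^{\pm1}$, $\pm1$, $0$ and $\infty$. The residue theorem therefore gives $\kappa_1\hA[gh]=-\Res_0\eta$. By \eqref{eq:Theta}, this is \eqref{R3}.

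\subsubsection{The cubic relation}\label{sss:cub}

Put $C=[A_1,A_{-1}]$. By \eqref{R2},
\[
[\hat C,\hH_1]=[\hA_2,\hA_{-1}]-[\hA_1,\hA_{-2}]+[\hA_1+\hA_{-1},\hA_0].
\]
The difference of the instances $r=-1$ and $r=-2$ of \eqref{eq:low} turns this into
\[
[\hat C,\hH_1]=\nu[\hA_1+\hA_{-1},\hA_0]-\frac{\kappa_1}2[\hA_0^2,\hH_1].
\]
On the other hand, \eqref{R2} gives $[\hA_0,\hH_2]=[\hA_1+\hA_{-1},\hH_1]$. Applying $\sD$, we get
\[
[\sD\hH_2,\hH_1]=[\hA_0,\hA_1+\hA_{-1}].
\]
Since $\sD\hat\theta=\nu\,\sD\hH_2+\frac{\kappa_1}2\hA_0^2$, we conclude that
\begin{equation}\label{eq:dual}
[\hat C+\sD\hat\theta,\hH_1]=0.
\end{equation}
Apply $\sD$ once more. As $\sD\hat C=-\hat C$, the result is $[\hat C-\hat\theta,\hA_0]=0$. This is \eqref{R4} for $r=0$. The other instances follow by applying powers of $\sT$. Theorem \ref{thm:hom} is proved. \qed

\subsection{Injectivity}\label{ss:inj}

We also write $\pi_n$ for the composite of $\pi_n$ with the map $\Li\to\Ei$.

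\begin{thm}\label{thm:inj}
If $u\in\K\otimes_\F\Li$ is non-zero, then $\pi_n(u)\ne0$ for all sufficiently large $n$. Consequently $\Li\cong\Ei$, and the same statement holds for $\Ei$.
\end{thm}

\begin{proof}
Let $d$ be minimal with $u\in\K\otimes F_d$. Write
\[
u\equiv\sum_jM_j\,A[f_j]\pmod{\K\otimes F_{d-1}},
\]
where the $M_j$ are distinct monomials in $H_1,\dots,H_m$, and $f_j\in\K\otimes P_d$. By Proposition \ref{pro:bound}, some $\Upsilon(f_j)$ is non-zero.

Let $n\ge d+m$, and substitute $z_a=sx_a$ for $1\le a\le d$. The shift $\Gamma_{x_1}\cdots\Gamma_{x_d}$ does not occur in $\pi_n(F_{d-1})$. By \eqref{eq:shift}, its coefficient in $\hA[f_j]$ is
\[
v_{x_1}\cdots v_{x_d}\,\Sym\Big(f_j\prod_{a<b}\Omega(z_a,z_b)\Big).
\]
By \eqref{eq:anti}, $\Omega(z,w)$ is the product of $g(w,z)/(z-w)$ and a symmetric function. So, up to a non-zero factor, the coefficient of this shift in $\pi_n(u)$ is
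\[
\sum_j\hat M_j\,\Upsilon(f_j)(z_1,\dots,z_d).
\]
The elements $\hH_1,\dots,\hH_m$ are algebraically independent over $\K(x_1,\dots,x_d)$, because $n-d\ge m$. Hence the sum is non-zero.
\end{proof}

This also finishes the proof of Theorem \ref{thm:lev}. Let $\mathcal S$ be the image of $\Upsilon$, with the algebra structure induced from the free algebra. It is the positive part of the elliptic Hall algebra \cite{SV2}.

\begin{cor}\label{cor:pbw}
There is an isomorphism of graded algebras
\[
\F[H_1,H_2,\dots]\ltimes\mathcal S\ \xrightarrow{\ \sim\ }\ \operatorname{gr}\Ei,
\]
where $[G,H_m]=d_mG$ for $G\in\mathcal S$.
\end{cor}

\begin{proof}
Proposition \ref{pro:bound} and \eqref{eq:rule} give a surjective homomorphism. The coefficient computed in the last proof shows that it is injective.
\end{proof}

\begin{rem}\label{rem:spec}
The operators $\hA_r$ and $\hH_m$ are Laurent polynomials in $k,l,k_0,l_0$. So they satisfy \eqref{R1}--\eqref{R4} when these four parameters are given any non-zero values in an extension of $\C(s,\tau)$. The proof of Theorem \ref{thm:inj} applies to such a specialization without change.
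\end{rem}

\section{Modular symmetry and surjectivity}\label{s:mod}

\subsection{The duality}

The following lemma completes the description of $\sD$ on the four generators.

\begin{lem}\label{lem:Dtheta}
For every $n\ge1$ we have $\sD\hat\theta=\hat\theta-\hat C$.
\end{lem}

\begin{proof}
Let $c_n=\hat C+\sD\hat\theta-\hat\theta$, so that $\sD c_n=-c_n$. By \eqref{eq:dual}, $c_n$ commutes with $\hH_1$. Applying $\sD$, we see that it also commutes with $\hA_0$. No non-trivial shift fixes $p_1(X)$, so $c_n$ is a rational function. As it commutes with $\hA_0$, it is fixed by every $\Gamma_y$. Hence $c_n\in\K$.

Let $B\subset\Ei$ be the subalgebra generated by $A_0,A_1,H_1$. It contains all the $A_r$, and it contains $\Theta_3$ by \eqref{eq:low}. We have
\[
\frac{\kappa_3}3H_3=\Theta_3-\kappa_1^2H_1\theta+\frac{\kappa_1^3}3H_1^3 .
\]
So the relation $[A_0,H_3]=A_3-A_{-3}$ shows that $[A_0,H_1\theta]\in B$. Apply $\pi_n$ and then $\sD$. By Lemma \ref{lem:sym}, we obtain
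\[
\big[(\hat\theta-\hat C+c_n)\hA_0,\hH_1\big]=\pi_n(b),
\]
where $b\in B$ does not depend on $n$. Hence there is an element $b'\in\Ei$, also independent of $n$, such that
\[
c_n\,\pi_n([A_0,H_1])=\pi_n(b').
\]

By the proof of Theorem \ref{thm:inj}, $\pi_n$ is injective on any given finite-dimensional subspace of $\K\otimes_\F\Ei$ once $n$ is large. For such $n$ we get $b'=c_n[A_0,H_1]$. Both $b'$ and $[A_0,H_1]\ne0$ are defined over $\F$, so $c_n\in\F$. Then $c_n=\sD c_n=-c_n$. Thus $c_n=0$ and $b'=0$.

Since $\hA_1\ne\hA_{-1}$ for every $n\ge1$, it follows that $c_n=0$ for all $n$.
\end{proof}

\begin{thm}\label{thm:mod}
The algebra $\Ei$ has an automorphism $\sT$ and anti-involutions $\sR$ and $\sD$, given by
\begin{align*}
\sT&\colon\ A_r\mapsto A_{r+1},\quad H_m\mapsto H_m,\\
\sR&\colon\ A_r\mapsto A_{-r},\quad H_m\mapsto H_m,\\
\sD&\colon\ A_0\leftrightarrow H_1,\quad A_1\mapsto A_1,\quad \theta\mapsto\theta-[A_1,A_{-1}].
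\end{align*}
They define an action of $PGL_2(\Z)$, in which they represent
\[
\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
respectively. The maps $\pi_n\colon\Ei\to\SH_n$ commute with $\sT$ and $\sD$.
\end{thm}

\begin{proof}
The defining relations are preserved by $\sT$ and $\sR$. For $\sR$ and \eqref{R3}, use $g(z_2^{-1},z_1^{-1})=e_2^{-3}g(z_1,z_2)$.

The formulae for $\sD$ define an anti-involution of the free algebra on $A_0,A_1,H_1,\theta$. By Lemmata \ref{lem:sym} and \ref{lem:Dtheta}, it is compatible with every $\pi_n$. By Theorem \ref{thm:inj}, it therefore descends to $\Ei$.

The group $PGL_2(\Z)$ is the reflection group of the $(2,3,\infty)$ triangle. Its Coxeter generators are the matrices of $\sD$, $\sR$ and $\sT\sR$. The corresponding three maps are involutions. It remains to check that $(\sD\sR)^2=(\sD\sT\sR)^3=1$.

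Since $\sR C=C$ and $\sD A_{-1}=A_{-1}$, the maps $\sD$ and $\sR$ commute on the four generators. The automorphism $\varrho=\sD\sT\sR$ permutes $A_0,A_1,H_1$ cyclically, and it sends $\theta$ to $\theta-C$. Now $C=[[A_0,H_1],A_1]$. The Jacobi identity gives $C+\varrho C+\varrho^2C=0$, so $\varrho^3=1$.
\end{proof}

\subsection{Surjectivity}

We argue by specialization to a quantum torus, as Schiffmann and Vasserot do in type $\mathsf A$ \cite{SV1}.

\begin{thm}\label{thm:surj}
The homomorphism $\pi_n$ is surjective.
\end{thm}

\begin{proof}
The image $I$ of $\pi_n$ is generated over $\K$ by $\hA_0,\hA_1,\hH_1,\hat\theta$. By Lemmata \ref{lem:sym} and \ref{lem:Dtheta}, it is stable under $\sD$ and $\sT$. Hence it contains all the $p_m(X)$, all the $p_m(Y)$, and $\sT(p_1(Y))$.

\emph{Step 1: a filtration of finite rank.}
Let $(\mathcal O,\mathfrak m)$ be the local ring of $\C(s)[\tau,k,l,k_0,l_0]$ at the point where all five variables equal $1$. Let $\mathcal H$ be the finite Hecke algebra over $\mathcal O$. It contains $\e$. Put
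\[
U_X=\mathcal H+\sum_{j,\pm}\mathcal HX_j^{\pm1},\qquad
U_Y=\mathcal H+\sum_{j,\pm}\mathcal HY_j^{\pm1}.
\]
By the formulae for $T_1,\dots,T_n$, the space $U_X$ is unchanged if $\mathcal H$ is placed on the right. By (D3), the same holds for $U_Y$. It follows that $U_Y=\mathcal H+\mathcal HT_0\mathcal H$. Formula \eqref{eq:T0} shows that $T_0X_j^{\pm1}\in U_XT_0+U_X$. Hence $U_YU_X\subset U_XU_Y$.

Let $G_d$ be the $\mathcal O$-span of the products $X^\lambda T_wY^\mu$ with $w\in W$ and $|\lambda|+|\mu|\le d$. Here $|\cdot|$ is the $\ell^1$-norm. We have just shown that $G_dG_{d'}\subset G_{d+d'}$. The union of the $G_d$ therefore spans $\HH_n$ over $\K$.

Modulo $\mathfrak m$, each $T_i$ becomes $\sigma_i$, and each $Y_j$ becomes a shift in $x_j$. The products $X^\lambda T_wY^\mu$ thus have linearly independent reductions. Since $\e G_d\e$ is a direct summand of $G_d$, its reduction is the space $Z_d$ of $W$-invariants in the span of the operators $x^\lambda\Gamma^\mu$ with $|\lambda|+|\mu|\le d$.

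Let $I_d\subset Z_d$ be the reduction of $I\cap\e G_d\e$. Then $I_dI_{d'}\subset I_{d+d'}$. By Nakayama's lemma, it suffices to prove that $I_d=Z_d$.

\emph{Step 2: the quantum torus.}
For $\mathbf v=(a,b)\in\Z^2$, put
\[
E^{(j)}_{\mathbf v}=s^{ab}\big(x_j^b\,\Gamma_{x_j}^a+x_j^{-b}\,\Gamma_{x_j}^{-a}\big),\qquad
E_{\mathbf v}=E_{-\mathbf v}=\sum_jE^{(j)}_{\mathbf v}.
\]
The space $Z_d$ is spanned by the sums of $E^{(j_1)}_{\mathbf v_1}\cdots E^{(j_r)}_{\mathbf v_r}$ over distinct $j_1,\dots,j_r$, where $\sum_i|\mathbf v_i|\le d$. Such a sum differs from $E_{\mathbf v_1}\cdots E_{\mathbf v_r}$ by a combination of similar sums with fewer factors. So it is enough to show that $E_{\mathbf v}\in I_{|\mathbf v|}$.

A direct calculation gives
\begin{equation}\label{eq:torus}
[E_{\mathbf v},E_{\mathbf w}]=\br{s^{\det(\mathbf v,\mathbf w)}}\,(E_{\mathbf v+\mathbf w}-E_{\mathbf v-\mathbf w}).
\end{equation}
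The elements $E_{(0,m)}$ and $E_{(m,0)}$ are the reductions of $p_m(X)$ and $p_m(Y)$. By Lemma \ref{lem:T}, the element $\sT(p_1(Y))$ lies in $\e G_2\e$ and reduces to $E_{(1,1)}$.

Repeated commutation with $E_{(0,1)}$ now gives $E_{(1,b)}\in I_{1+|b|}$ for every $b$. For $b\ne0$ and $a\ge1$, we have
\[
[E_{(1,0)},E_{(a,b)}]=\br{s^b}\big(E_{(a+1,b)}-E_{(a-1,b)}\big).
\]
Induction on $a$ gives $E_{(a,b)}\in I_{a+|b|}$, which completes the proof.
\end{proof}

\end{document}
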